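\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{remarks}[remark]{Remarks}
\newtheorem{example}{Example}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand\RE{\operatorname{Re}}

\begin{document}

\title{Normal functions, Hilbert's four squares and quaternionic bundles on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We use stem functions of quaternionic polynomials to remove denominators from sums of squares. We prove that every nonnegative ternary form becomes a sum of four squares of forms after multiplication by a power of $x^2+y^2+z^2$. Thus Hilbert's optimal number of squares is compatible with the uniform denominator of Reznick and Scheiderer. The same method shows that every finitely generated projective module over the ring of quaternionic polynomial functions on the two--sphere is free, in contrast with the case of the plane. Finally, we treat a non--compact surface: every nonnegative polynomial on the cylinder is a sum of eight squares.
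\end{abstract}

Keywords: Stem functions, Quaternions, Hilbert's 17th problem, Pythagoras number, Projective modules

Math.\ Subj.\ Class: 11E25, 14P05, 16D40, 30G35

\section{Introduction}

In \cite{Hilbert}, D.\ Hilbert proved that every nonnegative real form $f(x,y,z)$ is a sum of squares of rational functions. Four squares suffice (cf.\ \cite{Landau,Pfister}), and Cassels, Ellison and Pfister \cite{CEP} showed that three do not. The denominators in these representations depend on $f$. Reznick \cite{Re1} proved that, if $f$ is positive definite, one can use a power of
\[q:=x^2+y^2+z^2.\]
Scheiderer \cite{Sch} extended this to all nonnegative ternary forms, by showing that on a compact nonsingular real surface every nonnegative polynomial is a sum of squares (see \cite{DKMV} for a recent matrix version). Marshall \cite{Marshall} and Scheiderer and Wenzel \cite{SW} obtained similar results for the strip and for the cylinder. None of these theorems with prescribed denominators bounds the number of squares independently of $f$.

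The \emph{Pythagoras number} of a ring is the least $n$ such that every sum of squares in it is a sum of $n$ squares. Choi, Dai, Lam and Reznick \cite{CDLR} showed that it is infinite for $\R[x,y]$, and raised the problem of determining it for other affine surfaces. It is infinite for all the real surfaces treated in \cite{BK,OSZ,BGK}. If \emph{all} denominators without real zeros are allowed, Kowalczyk \cite{Ko} obtained the upper bound $12$ on nonsingular rational surfaces.

There is a parallel problem for modules. Ojanguren and Sridharan \cite{OS} found non--free projective modules over $\HH[x,y]$. On the sphere $S^2$, Barge and Ojanguren \cite{BO} and Swan \cite{Swan} showed that the algebraic classification of real vector bundles agrees with the topological one. Quaternionic bundles on $S^2$ are topologically trivial, so the corresponding statement over $\HH$ would say that all projective modules over $\HH[x,y,z]/(q-1)$ are free. We know of no earlier proof or disproof of this.

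In the present paper, we prove the following results.
\begin{itemize}
\item For every nonnegative ternary form $f$, there exist $m\ge0$ and forms $g_1,\dots,g_4$ such that $q^{2m}f=g_1^2+g_2^2+g_3^2+g_4^2$ (Theorem~\ref{forms}). The number four is optimal.
\item Every finitely generated projective module over $\HH[x,y,z]/(q-1)$ is free (Theorem~\ref{free}), and the Pythagoras number of the sphere is exactly four (Corollary~\ref{sphere4}).
\item Every nonnegative polynomial on $S^1\times\R$ is a sum of eight squares (Theorem~\ref{cylinder}). We do not determine the optimal number in this case.
\end{itemize}

Our division step parallels the work of Ghiloni and Perotti \cite{GP} on slice regular functions, whose terminology we adopt. They study a quaternionic function through its \emph{stem function}, which takes values in $\HH\otimes_\R\C$. At a zero of the \emph{normal function}, the stem function vanishes or is a zero--divisor, and their Remainder Theorem turns this fact into a division. For polynomials, normal functions are exactly the sums of four squares. In two variables, the stem function is a zero--divisor along a whole complex curve, and its image is a line which moves along the curve. The main step is to make this line constant, multiplying by a polynomial of norm one. A division then removes one factor of the denominator. The general scheme, in which a multiplier is removed one prime at a time, is the classical descent of Euler for sums of four squares.

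The paper is organized as follows. Section~\ref{sec:stem} introduces stem functions and the division along a curve. In Section~\ref{sec:onevar}, we reduce to denominators which depend on one variable. Section~\ref{sec:sphere} deals with the sphere and Section~\ref{sec:forms} with ternary forms. Section~\ref{sec:cylinder} concerns the cylinder, where we move the zeros of a slice regular polynomial instead of straightening them.

\section{Stem functions of quaternionic polynomials}
\label{sec:stem}

\subsection{Stem functions and normal functions}

Let $A$ be a commutative $\R$--algebra. We set $A_\C:=A\otimes_\R\C$ and $A_\HH:=A\otimes_\R\HH$, and we regard $\C=\langle1,i\rangle$ as a subalgebra of $\HH$. Let $a\mapsto\bar a$ be the conjugation of $A_\C$ which fixes $A$. Every $\xi\in A_\HH$ can be written uniquely as $\xi=a+bj$, with $a,b\in A_\C$. Its conjugate is $\xi^c:=\bar a-bj$.

\begin{definition}
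The \emph{normal function} and the \emph{stem function} of $\xi=a+bj$ are
\[N(\xi):=\xi\xi^c=a\bar a+b\bar b\in A,\qquad
\hat\xi:=\begin{pmatrix}a&b\\-\bar b&\bar a\end{pmatrix}\in M_2(A_\C).\]
\end{definition}

The map $\xi\mapsto\hat\xi$ is a ring homomorphism. It transforms $\xi^c$ into the adjugate matrix of $\hat\xi$, and $\det\hat\xi=N(\xi)$. In particular, $N$ is multiplicative. The constant quaternions of norm one give the group $SU(2)$.

\begin{remarks}\label{rem1}
$(1)$ If $A$ is the coordinate ring of a real variety, $\hat\xi$ is the holomorphic extension of $\xi$ to the complex points, with values in $\HH\otimes_\R\C\simeq M_2(\C)$. For $A=\R[t]$, we recover the stem function and the normal function of a slice regular polynomial, as defined in \cite{GP}.

$(2)$ Let $E\supseteq\R$ be a field. If $E$ is formally real, then $N(\xi)\ne0$ for $\xi\neq0$, and $E_\HH$ is a division algebra. If instead $N(\xi)=0$ for some $\xi\ne0$, then $E_\HH\simeq M_2(E)$, conjugation corresponds to the adjugate, and $\xi$ has rank one.
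\end{remarks}

We will use the following classical result. By stereographic projection, it applies also to the function fields of the sphere and of the cylinder.

\begin{theorem*}[Hilbert \cite{Hilbert,Landau}; Cassels, Ellison and Pfister \cite{CEP}]
Every element of $\R(x,y)$ which is nonnegative where defined is a sum of four squares in $\R(x,y)$. The Motzkin polynomial $1+x^4y^2+x^2y^4-3x^2y^2$ is nonnegative and is not a sum of three squares in $\R(x,y)$.
\end{theorem*}

\subsection{Division along a complex curve}

For a row $G=(g_1,\dots,g_n)$ with entries in $A_\HH$, let $G^*G$ be the $n\times n$ matrix $(g_r^cg_s)$, and let $\hat G$ be the $2\times2n$ matrix $(\hat g_1,\dots,\hat g_n)$. If $n=1$, then $G^*G=N(G)$. Notice that $(uG)^*(uG)=N(u)\,G^*G$ for $u\in A_\HH$.

In this subsection, $\pi$ is a prime element of $A_\C$ and $F$ is the fraction field of $A_\C/(\pi)$.

\begin{proposition}[Remainder Theorem along a curve]\label{remainder}
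Assume that $\pi\bar\pi$ divides all the entries of $G^*G$. Then the following statements hold.
\begin{itemize}
\item[$(1)$] Modulo $\pi$, all the columns of $\hat G$ lie on one line $Fv\subset F^2$.
\item[$(2)$] If $u\in A_\HH$ and the first coordinate of $\hat uv\in F^2$ is zero, then $uG=\pi G'$ for a row $G'$ with entries in $A_\HH$. Moreover, $N(u)\,G^*G=\pi\bar\pi\,G'^*G'$.
\end{itemize}
\end{proposition}
\begin{proof}
Up to sign, the entries of the stem function of $g_r^cg_s$ are the determinants formed by a column of $\hat g_r$ and a column of $\hat g_s$. They vanish modulo $\pi$, which proves (1). Under the hypothesis of (2), the first row of $\hat u\hat G$ is divisible by $\pi$. This means that $ug_r=a_r+b_rj$ with $a_r,b_r\in(\pi)$, i.e.\ $ug_r\in\pi A_\HH$. The last equality follows from $N(\pi)=\pi\bar\pi$.
\end{proof}

The next lemma produces the elements $u$. For $\phi\in F$, we set
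\[U(\phi):=\begin{pmatrix}1&0\\\phi&1\end{pmatrix}.\]

\begin{lemma}\label{unipotent}
$(1)$ Let $g=a+bj\in A_\HH$, with $\pi\mid b$ and $\pi\nmid N(g)$. Modulo $\pi$, the stem function of $g\,i\,g^c\,i^{-1}$ is $N(g)\,U(-2\bar b/a)$, and $\hat g\,U(\phi)\,\hat g^{-1}=U(\phi\bar a/a)$.

$(2)$ A subgroup of $SL_2(F)$ or of $PGL_2(F)$ which contains $U(\phi)$ and the elements of $SU(2)$ contains $U(\lambda\phi)$ for every $\lambda\in\C$.
\end{lemma}
\begin{proof}
Modulo $\pi$, we have $N(g)=a\bar a$, and the stem function of $g\cdot(ig^ci^{-1})$ is
\[\begin{pmatrix}a&0\\-\bar b&\bar a\end{pmatrix}\begin{pmatrix}\bar a&0\\-\bar b&a\end{pmatrix}
=\begin{pmatrix}a\bar a&0\\-2\bar a\bar b&a\bar a\end{pmatrix}.\]
The second formula in (1) is a direct computation. Applied to constants $g\in\C$ of modulus one, it gives (2) for $|\lambda|=1$. The general case follows, since $U(\phi+\psi)=U(\phi)U(\psi)$ and every complex number is a sum of numbers of modulus one.
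\end{proof}

\section{Denominators in one variable}
\label{sec:onevar}

The following statement is a variant of the theorem of Cassels \cite{Cassels} (see \cite{Tignol} for algebras with involution). We need it for conics without rational points, so we include a proof by the standard method of self--dual lattices.

\begin{proposition}\label{onevar}
Let $K\supseteq\R$ be a field and let $X$ be a smooth projective geometrically connected curve of genus zero over $K$, with formally real function field $E$. Let $\Oc$ be the ring of functions regular outside a closed point $\infty$ of $X$. Let $G_0$ be a row over $E_\HH$ such that $G_0^*G_0$ has entries in $\Oc_\HH$. Then there exists $\gamma\in E_\HH$ such that $N(\gamma)\in K\setminus\{0\}$ and $\gamma G_0$ has entries in $\Oc_\HH$.
\end{proposition}
\begin{proof}
We can assume that $G_0=(g_1,\dots,g_n)\ne0$. On $E_\HH=E^4$, consider the standard bilinear form $\RE(u^cv)$. By a lattice we mean a finitely generated $\Oc$--submodule of rank four, and $L^\vee$ denotes the dual of a lattice $L$. Since $\Oc$ is a Dedekind ring, duality is an involution which exchanges sums and intersections. The lattice $\Oc_\HH$ is self--dual.

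Let $L:=\sum_rg_r\Oc_\HH$. It is stable under right multiplication by $i$ and $j$. Therefore $L^\vee=\{u\ |\ u^cL\subseteq\Oc_\HH\}$, and the hypothesis says that $L\subseteq L^\vee$. Set $M:=L+(\Oc_\HH\cap L^\vee)$. By the modular law,
\[M^\vee=L^\vee\cap(\Oc_\HH+L)=L+(\Oc_\HH\cap L^\vee)=M.\]
Extend $M$ to a vector bundle of rank four on $X$, taking at $\infty$ the lattice spanned by $1,i,j,k$. This bundle is self--dual, so it has degree zero. By the Riemann--Roch theorem, it has a global section $u\ne0$. The function $N(u)=\RE(u^cu)$ is nonzero and regular on all of $X$, so it belongs to $K$. Since $u\in M\subseteq L^\vee$, we can take $\gamma:=u^c$.
\end{proof}

\section{Normal functions on the sphere}
\label{sec:sphere}

In this section, $A:=\R[x,y,z]/(q-1)$ and $E$ is its fraction field. We set $\zeta:=x+iy\in A_\C$, so that $\zeta\bar\zeta=1-z^2$.

\subsection{Straightening of zero--divisors}

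Let $p\in\C\setminus\R$. Then $\pi:=z-p$ is prime in $A_\C$, and
\[R:=A_\C/(\pi)=\C[\zeta,\zeta^{-1}],\quad\text{with }\bar\zeta=(1-p^2)\zeta^{-1}\text{ in }R.\]

\begin{example}
Let $\xi=2z+\zeta j$. Its normal function $1+3z^2$ vanishes on the curve $z=p=i/\sqrt3$. There the first column of $\hat\xi$ is $(2p,-\bar\zeta)$, whose direction is not constant. Hence no nonzero constant $u$ satisfies the hypothesis of Proposition~\ref{remainder}(2).
\end{example}

\begin{proposition}\label{straight}
Every element of $SL_2(R)$ is the reduction modulo $\pi$ of $\hat u$, for some $u\in A_\HH$ with $N(u)=1$.
\end{proposition}
\begin{proof}
These reductions form a subgroup $\Gamma$ of $SL_2(R)$ which contains $SU(2)$. For small $\epsilon>0$, the polynomial $1-\epsilon^2(z-p)(z-\bar p)(1-z^2)$ is nonnegative on the whole real line. It is then equal to $a\bar a$ for some $a\in\C[z]$. The two elements
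\[a+\epsilon\pi\zeta j\quad\text{and}\quad a+\epsilon\pi\bar\zeta j\]
have norm one. Modulo $\pi$, both $a$ and $\bar\pi=p-\bar p$ are nonzero constants. By Lemma~\ref{unipotent}, $\Gamma$ contains $U(\lambda\zeta)$ and $U(\lambda\zeta^{-1})$ for every $\lambda\in\C$.

Since $\hat\jmath\,U(\phi)\,\hat\jmath^{-1}=U(-\phi)^T$, the group $\Gamma$ contains also their transposes. The identity
\[U(\phi)^T\,U(-\phi^{-1})\,U(\phi)^T\,\hat\jmath^{-1}=\operatorname{diag}(\phi,\phi^{-1}),\]
with $\phi=\lambda\zeta$ and $\lambda\ne0$, shows that $\Gamma$ contains $\operatorname{diag}(\zeta,\zeta^{-1})$ and $\operatorname{diag}(\lambda,\lambda^{-1})$. By the singular value decomposition, $\Gamma\supseteq SL_2(\C)$. Conjugating $U(\lambda)$ and $U(\lambda\zeta)$ by powers of $\operatorname{diag}(\zeta,\zeta^{-1})$, we get $U(\lambda\zeta^n)$ for every integer $n$. Therefore $\Gamma$ contains all the elementary matrices. They generate $SL_2(R)$, because $R$ is a Euclidean ring.
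\end{proof}

\subsection{Removal of denominators}

\begin{theorem}\label{main}
Let $G_0$ be a row over $E_\HH$ such that $G_0^*G_0$ has entries in $A_\HH$. Then there exists $\gamma\in E_\HH$ such that $N(\gamma)=1$ and $\gamma G_0$ has entries in $A_\HH$.
\end{theorem}

Let $\Cc$ be the set of nonzero $c\in A$ of the form $c=N(\gamma)$, where $\gamma\in E_\HH$ and $\gamma G_0$ has entries in $A_\HH$. It is stable under multiplication by positive constants, and we must show that $1\in\Cc$. We first establish three rules.

\begin{lemma}\label{rules}
Let $c\in\Cc$ and $c'\in A$.
\begin{itemize}
\item[$(1)$] If $c=(z-p)^2c'$ with $-1<p<1$, then $c'\in\Cc$.
\item[$(2)$] If $c=(z-p)(z-\bar p)c'$ with $p\in\C\setminus\R$, then $c'\in\Cc$. The same holds with $x$ in place of $z$.
\item[$(3)$] If $c=hc'$, where $h=\operatorname{sign}(p)(p-z)$ with $p$ real and $|p|\ge1$, then $wc'\in\Cc$ for some polynomial $w\in\R[x]$ which is positive on $\R$.
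\end{itemize}
\end{lemma}
\begin{proof}
Let $c=N(\gamma)$, with $G:=\gamma G_0$ polynomial. Then $G^*G=c\,G_0^*G_0$.

In case (1), the entries of $G$ have norm zero on the real circle $z=p$. They vanish on it, so they are divisible by $z-p$. We replace $\gamma$ by $\gamma/(z-p)$.

In case (2), let $\pi=z-p$ and let $v\in R^2$ span the line given by Proposition~\ref{remainder}(1). Since $R$ is a principal ideal domain, some element of $SL_2(R)$ annihilates the first coordinate of $v$. By Proposition~\ref{straight}, it comes from an element $u\in A_\HH$ of norm one. By Proposition~\ref{remainder}(2), the row $\pi^{-1}uG$ is polynomial, and $N(\pi^{-1}u\gamma)=c'$. The statement for $x$ follows by symmetry.

In case (3), choose $s\in\R$ with $s+s^{-1}=2p$ and set $\eta:=xi+yj+(z-s)k$. Then $N(\eta)=1-2sz+s^2=2|s|h$. The ring
\[A/(h)=\R[x,y]/(x^2+y^2+p^2-1)\]
is a domain, whose fraction field $L$ has degree two over $\R(x)$. The image of $\eta$ in $L_\HH$ is nonzero and has norm zero. Hence $L_\HH\simeq M_2(L)$ and $\eta$ has rank one. As in Proposition~\ref{remainder}(1), the columns of the images of all the entries of $G$ lie on one line $Lv\subset L^2$.

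Consider the equation $\eta\nu v=0$ in the unknown $\nu\in\R(x)_\HH$. It is one linear condition with values in $L$, i.e.\ two conditions over $\R(x)$ on four unknowns. It has a solution $\nu\ne0$, and we can assume that the four components of $\nu$ are polynomials in $x$ without a common factor. Then $N(\nu)$ is positive on $\R$. The row $\eta\nu G$ is divisible by $h$, and $N(h^{-1}\eta\nu\gamma)=2|s|N(\nu)c'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Proposition~\ref{onevar} to the conic $x^2+y^2=1-z^2$ over $K=\R(z)$, which has only one closed point at infinity. After multiplying $\gamma$ by a polynomial in $z$, we get an element $c\in\Cc\cap\R[z]$. Being a sum of squares in $E$, it is nonnegative on $[-1,1]$. Up to a positive constant, $c$ is therefore a product of factors of the three types considered in Lemma~\ref{rules}. We remove the factors of the first two types. We exchange each factor of the third type for a polynomial in $x$ which is positive on $\R$, and we remove this polynomial by the second rule. A positive constant remains.
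\end{proof}

\begin{corollary}\label{sphere4}
Every polynomial function which is nonnegative on $S^2$ is a sum of four squares in $A$. The Pythagoras number of $A$ is four.
\end{corollary}
\begin{proof}
By Hilbert's theorem, such a function is $N(G_0)$ for some $G_0\in E_\HH$, and Theorem~\ref{main} applies with $n=1$. For the lower bound, compose the Motzkin polynomial with the stereographic projection and multiply by $(1-z)^6$.
\end{proof}

\subsection{Projective modules}

\begin{theorem}\label{free}
Every finitely generated projective module over the ring $A_\HH=\HH[x,y,z]/(q-1)$ is free.
\end{theorem}
\begin{proof}
Conjugation exchanges left and right modules. Let $P\neq0$ be a finitely generated projective right module, and let $r$ be the dimension of $P\otimes_AE$ over $E_\HH$. As an $A$--module, $P$ is locally free of rank $4r$.

Assume that $r\ge2$. We use the usual general position argument. Let $W$ be a finite--dimensional real subspace of $\operatorname{Hom}_{A_\HH}(P,A_\HH)$ which generates it over $A$. At a complex point of the sphere, the homomorphisms from the fibre of $P$ to $M_2(\C)$ form the space of $2\times2r$ matrices, and $W\otimes\C$ maps onto this space. The non--surjective homomorphisms are the matrices of rank at most one. They have codimension $2r-1\ge3$, while the sphere has dimension two. The elements of $W\otimes\C$ which are non--surjective at some point are then contained in a proper algebraic subset. An element of $W$ outside this subset is surjective, so $P\simeq P'\oplus A_\HH$. By induction, we are reduced to the case $r=1$.

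If $r=1$, then $P$ is isomorphic to a right ideal $I$ of $A_\HH$. Let $\m$ be a maximal ideal of $A$. The module $I/\m I$ has the same dimension as the simple algebra $(A/\m)_\HH$, so it is free of rank one. By Nakayama's Lemma, $I_\m$ is generated by one element $\xi_\m\in I$. The ideal of $A$ generated by $N(I)$ is then locally principal, generated at $\m$ by $N(\xi_\m)$.

The ring $A$ is factorial by Nagata's criterion, because $1-z$ is prime and $A[(1-z)^{-1}]$ is a localization of a polynomial ring. Hence $N(I)$ generates a principal ideal $(f)$. Near each point of $S^2$, the function $f$ is the product of a normal function and of a nonvanishing function. Since $S^2$ is connected, $f$ does not change sign, and we can assume that $f\ge0$. Write $f=N(\delta)$, with $\delta\in E_\HH$.

Let $\xi_1,\dots,\xi_n$ generate $I$, and set $G_0:=\delta^{-1}(\xi_1,\dots,\xi_n)$. The entries $\xi_l^c\xi_s/f$ of $G_0^*G_0$ belong to $A_\HH$, since this is true at every $\m$. Let $\gamma$ be given by Theorem~\ref{main}. Then $I':=\gamma\delta^{-1}I$ is a right ideal of $A_\HH$ isomorphic to $I$. It contains the norms of its elements, which are the functions $N(\xi)/f$ with $\xi\in I$. These generate the unit ideal of $A$. Therefore $I'=A_\HH$.
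\end{proof}

\begin{remark}
The kernel of the row $(x+i,\,y+j)$ is a non--free projective module over $\HH[x,y]$ (cf.\ \cite{OS}). By the theorem, it becomes free when it is pulled back to the sphere. On $S^4$, the quaternionic Hopf bundle gives a non--free module. We leave open the case of $S^3$.
\end{remark}

\section{Ternary forms}
\label{sec:forms}

In this section, $A:=\R[x,y,z]$ and all the elements of $A_\HH$ are homogeneous.

\begin{theorem}[Four squares with uniform denominator]\label{forms}
Let $f$ be a nonnegative ternary form. Then there exist $m\ge0$ and real forms $g_1,\dots,g_4$ such that
\[(x^2+y^2+z^2)^{2m}f=g_1^2+g_2^2+g_3^2+g_4^2.\]
The statement is false with three squares.
\end{theorem}

We can assume that $f\ne0$. Let $\Cc$ now denote the set of nonzero forms $c$ such that $q^mcf=N(\xi)$ for some $m\geq0$ and some homogeneous $\xi\in A_\HH$. We will remove from $c$ factors $\pi\bar\pi$, where $\pi$ is a complex linear form.

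Multiplying $\pi$ by a complex constant, we can make the sum of the squares of its coefficients real and nonnegative. The real and imaginary parts of $\pi$ are then orthogonal. After a rescaling and an orthogonal change of coordinates, we get
\[\pi=x+i\beta y,\quad\text{with }0\le\beta\le1.\]
We call $\pi$ \emph{isotropic} if $\beta=1$, i.e.\ if the squares of its coefficients have sum zero.

Let $F$ be the fraction field of $A_\C/(\pi)$. Let $\Gamma$ be the set of the classes in $PGL_2(F)$ of the matrices $\hat u$, where $u\in A_\HH$ is homogeneous and $N(u)$ is a power of $q$. It is a group, since $u^c$ gives the inverse class. It contains the classes of $SU(2)$ and the class given by
\[g:=a+\pi j,\quad\text{where }a:=z+i\sqrt{1-\beta^2}\,y,\]
because $N(g)=q$. By Lemma~\ref{unipotent},
\begin{equation}\label{eq1}
U(\lambda\bar\pi/a)\in\Gamma\quad\text{for every }\lambda\in\C.
\end{equation}

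\begin{lemma}\label{noniso}
If $\pi\bar\pi c'\in\Cc$ and $\pi$ is not isotropic, then $c'\in\Cc$.
\end{lemma}
\begin{proof}
Let $q^m\pi\bar\pi c'f=N(\xi)$. If $\beta=0$, then $\xi$ vanishes on the real plane $x=0$, and we divide it by $x$.

Let $0<\beta<1$. Modulo $\pi$, the forms $a,\bar a$ are independent, and $\bar\pi=-2i\beta y$ is a nonzero constant multiple of $a-\bar a$. Set $\sigma:=\bar a/a\in F$. By \eqref{eq1}, $\Gamma$ contains $U(\lambda(1-\sigma))$ for every $\lambda\in\C$. Conjugation by $\hat g$ multiplies the argument of $U$ by $\sigma$. Therefore
\[U(\phi)\in\Gamma\quad\text{for every }\phi\in(1-\sigma)\,\C[\sigma].\]

Since $\xi$ is homogeneous, the line of Proposition~\ref{remainder}(1) is spanned by a nonzero vector $v=(v_1,v_2)\in\C[\sigma]^2$. Let $d$ be the larger of the degrees of $v_1,v_2$. Applying an element of $SU(2)$, we can assume that $\deg v_1<\deg v_2=d$. If $v_1\ne0$, choose
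\[\phi=\lambda(1-\sigma)\sigma^{d-\deg v_1-1}\]
in such a way that $\deg(v_2+\phi v_1)<d$. Then both coordinates of $U(\phi)v$ have degree less than $d$. After finitely many steps, we get an element of $\Gamma$ which annihilates the first coordinate of $v$. Let it be the class of $\hat u$. Proposition~\ref{remainder}(2) gives $u\xi=\pi\xi'$, with $N(\xi')=N(u)\,q^mc'f$.
\end{proof}

If $\pi$ is isotropic, the line $\pi=0$ is tangent to the conic $q=0$, and conjugation by $\hat g$ gives nothing new. In this case, we exchange $\pi$ for other factors.

\begin{lemma}\label{iso}
If $\pi\bar\pi c'\in\Cc$ and $\pi$ is isotropic, then $\pi_1\bar\pi_1\cdots\pi_n\bar\pi_n\,c'\in\Cc$ for some non--isotropic linear forms $\pi_1,\dots,\pi_n$, with $n\ge0$.
\end{lemma}
\begin{proof}
Here $\pi=x+iy$ and $a=z$. We identify $A_\C/(\pi)$ with $\C[x,z]$, so that $\bar\pi=2x$ modulo $\pi$. Let $q^m\pi\bar\pi c'f=N(\xi)$. The line of Proposition~\ref{remainder}(1) is spanned by a pair $v=(v_1,v_2)$ of coprime forms of the same degree in $\C[x,z]$. Let $v^\pm\in\C^2\setminus\{0\}$ be the values of $v$ at $(x,z)=(\pm i,1)$.

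We claim that, after multiplying $\xi$ on the left by an element whose norm is a power of $q$, we can choose $v$ (no longer necessarily coprime) such that
\begin{equation}\label{eq2}
v_1^+\overline{v_1^-}+v_2^+\overline{v_2^-}\ne0.
\end{equation}
Indeed, applying an element of $SU(2)$, we can assume that $v_1^+v_1^-\ne0$. By \eqref{eq1}, we can then replace $v$ with $(zv_1,\,zv_2+\lambda xv_1)$, for any $\lambda\in\C$. This replaces $v_2^\pm$ with $v_2^\pm\pm i\lambda v_1^\pm$. The left side of \eqref{eq2} becomes $-|\lambda|^2v_1^+\overline{v_1^-}+O(|\lambda|)$, which is nonzero for large $\lambda$.

Now regard $v_1,v_2$ as elements of $A_\C$, and set $\nu:=v_2-v_1j$. The first row of $\hat\nu$ annihilates $v$. By Proposition~\ref{remainder}(2), we have $N(\nu)c'\in\Cc$. The form $N(\nu)=v_1\bar v_1+v_2\bar v_2$ is a nonnegative binary form in $x,z$. Up to a positive constant, it is a product of factors $\pi_l\bar\pi_l$. Its value at $(i,1)$ is the left side of \eqref{eq2}. Hence it is not divisible by $x\pm iz$, and no $\pi_l$ is isotropic.
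\end{proof}

\begin{proof}[Proof of Theorem~\ref{forms}]
Apply Hilbert's theorem to $f(x,1,z)$, and then Proposition~\ref{onevar} with $K=\R(x)$ and $\Oc=K[z]$. Clearing denominators, we get $c_0(x)f(x,1,z)=N(\xi_0)$, with $c_0\ne0$ a polynomial and $\xi_0\in\R[x,z]_\HH$. For large $n$, the element $y^n\xi_0(x/y,z/y)$ is a homogeneous polynomial. Its normal function is $cf$, where $c$ is a nonnegative binary form in $x,y$.

Thus $\Cc$ contains a product of factors $\pi\bar\pi$. By Lemma~\ref{iso}, it contains such a product without isotropic factors. By Lemma~\ref{noniso}, it contains $1$, i.e.\ $q^mf=N(\xi)$. If $m$ is odd, we multiply $\xi$ by $xi+yj+zk$. The last assertion follows from the theorem of Cassels, Ellison and Pfister.
\end{proof}

\begin{remarks}
$(1)$ By a linear change of coordinates, $q$ can be replaced by any positive definite quadratic form.

$(2)$ The exponent $m$ cannot be bounded in terms of the degree of $f$, by a theorem of Reznick \cite{Re2}. In our proof, the number of factors used in Lemma~\ref{unipotent}(2) depends on $|\lambda|$.

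$(3)$ A nonnegative regular function on $\R^2$ can be written as $f/h^2$, where $f,h$ are polynomials and $h$ has no real zeros. By the theorem, it is a sum of four squares of regular functions. For the plane, this replaces the bound $12$ of \cite{Ko} with the exact value.
\end{remarks}

\section{The cylinder}
\label{sec:cylinder}

Let $B:=\R[\cos\theta,\sin\theta]$ and let $K$ be its fraction field. The coordinate ring of the cylinder is $B[t]$. A maximal ideal of the Dedekind ring $B$ is called \emph{real} or \emph{non--real} according to whether its residue field is $\R$ or $\C$. By the Fej\'er--Riesz theorem, every nonnegative element of $B$ is equal to $a\bar a$ for some $a\in B_\C$.

Every nonnegative $f\in K[t]$ is the normal function of an element of $K[t]_\HH$. Indeed, Hilbert's theorem and Proposition~\ref{onevar} give $cf=N(\xi)$, with $\xi\in K[t]_\HH$ and $c\in K$ nonzero and nonnegative. We write $c=a\bar a$, with $a\in K_\C$, and replace $\xi$ with $a^{-1}\xi$.

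The elements of norm one in $B[t]_\HH$ do not depend on $t$, so Proposition~\ref{straight} has no analogue here. We use instead the structure of the zeros of a slice regular polynomial (cf.\ \cite{GP}). At each simple root of the normal function, the stem function has a kernel. These kernels determine a monic polynomial, and we are free to move them.

\begin{proposition}\label{avoid}
Let $f\in B[t]$ be nonzero and nonnegative, and let $\Sigma$ be a non--empty finite set of non--real maximal ideals of $B$. Then $cf=N(\xi)$ for some $\xi\in B[t]_\HH$ and some $c\in B$ which belongs to no ideal of $\Sigma$.
\end{proposition}
\begin{proof}
Let $\Oc$ be the localization of $B$ at $\Sigma$, a principal ideal domain. It is enough to find $\xi\in\Oc[t]_\HH$ and a unit $c$ of $\Oc$ with $cf=N(\xi)$. By Gauss's Lemma, we can remove a square factor and assume that $f\in\Oc[t]$ is square--free in $K[t]$. Since $f$ is a normal function over $K$, it has even degree $2d$. If $e$ is its leading coefficient, then $f/e=N(\eta_0)$, with $\eta_0\in K[t]_\HH$ monic of degree $d$.

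For $\m\in\Sigma$, let $\Oc_\m$ and $K_\m$ be the completions of $\Oc$ and $K$. By Hensel's Lemma, $-1$ is a square in $\Oc_\m$. Therefore $(\Oc_\m)_\HH\simeq M_2(\Oc_\m)$, with $N$ corresponding to the determinant. Write $f=t^df_1+f_2$, with $\deg f_2<d$, and set
\[\xi_\m:=\begin{pmatrix}t^d&-1\\f_2&f_1\end{pmatrix}\in M_2(\Oc_\m[t]).\]
Its determinant is $f$, and its coefficient $u_\m$ of $t^d$ has determinant $e$. Then $\eta_\m:=u_\m^{-1}\xi_\m$ is monic of degree $d$ over $K_\m$, and $N(\eta_\m)=f/e$.

Let $L:=K[t]/(f)$, a product of fields. Since $f$ is square--free, $\eta_0$ is nonzero, and hence of rank one, in each factor of $L_\HH$. The same holds for $\eta_\m$ in each factor of $(L\otimes_KK_\m)_\HH$. The left ideal $W:=L_\HH\,\eta_0^c$ thus has dimension $4d$ over $K$. The space $V$ of the elements of $K[t]_\HH$ of degree less than $d$ has the same dimension. For $\gamma\in L_\HH$, consider the linear map
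\[T_\gamma:V\to W,\qquad T_\gamma(\omega):=\omega\gamma\eta_0^c.\]
We use the same notation after extending scalars to $K_\m$.

Choose an invertible $\gamma_\m\in(L\otimes_KK_\m)_\HH$ such that $\gamma_\m\eta_0^c$ and $\eta_\m^c$ have the same image in each factor. Then $\omega\gamma_\m\eta_0^c=0$ if and only if $f$ divides $\omega\eta_\m^c$. This holds for $\omega=\eta_\m$. If $\deg\omega<d$, it forces $\omega=0$, because $\eta_\m^c$ is monic of degree $d$. Therefore $T_{\gamma_\m}$ is bijective, and
\[\eta_\m=t^d-T_{\gamma_\m}^{-1}(t^d\gamma_\m\eta_0^c).\]

By the approximation theorem for valuations, we can choose $\gamma\in L_\HH$ and $u\in K_\HH$ as close as we like to $\gamma_\m$ and $u_\m$, simultaneously for all $\m\in\Sigma$. Then $\gamma$ and $T_\gamma$ are invertible, and the monic polynomial
\[\eta:=t^d-T_\gamma^{-1}(t^d\gamma\eta_0^c)\in K[t]_\HH\]
is close to each $\eta_\m$. From $\eta\gamma\eta_0^c=0$, we get $N(\eta)\,\gamma\eta_0^c=0$ in $L_\HH$. Since $\gamma\eta_0^c$ is nonzero in each factor, $f$ divides $N(\eta)$. Hence $N(\eta)=f/e$.

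The polynomial $\xi:=u\eta$ is close to each $\xi_\m$, so its coefficients belong to $\Oc_\HH$. Finally, $N(\xi)=cf$, where $c=N(u)/e$ is close to $1$ at each $\m$, and so is a unit of $\Oc$.
\end{proof}

\begin{theorem}\label{cylinder}
Every $f\in B[t]$ which is nonnegative on $S^1\times\R$ is a sum of eight squares in $B[t]$.
\end{theorem}
\begin{proof}
Let $f=N(\xi)\ne0$, with $\xi\in K[t]_\HH$. The coefficients of $\xi$ have no poles at real points. Otherwise, after multiplying by a power of a uniformizer and reducing, we would get a nonzero element of $\R[t]_\HH$ of norm zero. The ideal $\{b\in B\ |\ b\xi\in B[t]_\HH\}$ is therefore contained in no real maximal ideal. The sum of the squares of a set of generators is an element of this ideal which is positive on $S^1$. Hence
\[c_1f=N(\xi_1),\quad\text{with }\xi_1\in B[t]_\HH\text{ and }c_1\in B\text{ positive on }S^1.\]
If $c_1$ is a unit, it is a constant and we are done. Otherwise, apply Proposition~\ref{avoid} to the set of maximal ideals containing $c_1$. We get $c_2f=N(\xi_2)$, where $c_2\ge0$ and $b_1c_1+b_2c_2=1$ for some $b_1,b_2\in B$.

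Since $c_1>0$, the Weierstrass theorem gives $h\in B$ such that $\sigma_2:=b_2+hc_1$ satisfies $0<\sigma_2<(1+\max c_2)^{-1}$ on $S^1$. Set $\sigma_1:=b_1-hc_2$. Then $\sigma_1c_1=1-\sigma_2c_2>0$, so also $\sigma_1$ is positive. Writing $\sigma_l=a_l\bar a_l$, we conclude that
\[f=\sigma_1c_1f+\sigma_2c_2f=N(a_1\xi_1)+N(a_2\xi_2).\qedhere\]
\end{proof}

\begin{corollary}
If $f\in\R[x,t]$ is nonnegative on the strip $[-1,1]\times\R$, then $f=s_0+(1-x^2)s_1$, where $s_0$ and $s_1$ are sums of eight squares in $\R[x,t]$.
\end{corollary}
\begin{proof}
Write $f(\cos\theta,t)=\sum_{l=1}^8\big(g_l(\cos\theta,t)+\sin\theta\;h_l(\cos\theta,t)\big)^2$, and take the even part with respect to $\theta$.
\end{proof}

\begin{remark}
Without a bound on the number of squares, the corollary is due to Marshall \cite{Marshall} and the theorem to Scheiderer and Wenzel \cite{SW}. The idea of gluing local representations by a partition of unity appears in \cite{Marshall} and in \cite{Sch}. The bound comes from Proposition~\ref{avoid}, which reduces the number of pieces to two. Together with \cite{CEP}, Theorem~\ref{cylinder} shows that the Pythagoras number of the cylinder lies between four and eight. Its exact value remains open.
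\end{remark}

\end{document}
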